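\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\dom}{\mathsf{dom}}
\newcommand{\im}{\mathsf{im}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
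\newcommand{\diag}{\operatorname{diag}}

\title[Kato estimates from doubling and Poincar\'e]{Kato square root estimates from doubling and Poincar\'e inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quadratic estimates for perturbed Dirac operators, and hence the Kato square root estimate, on complete metric measure spaces that are doubling and support an $L^2$ Poincar\'e inequality. For matrix degenerate operators this removes the hypothesis on the injectivity radius of the adapted metric, and it gives homogeneous estimates when the Ricci curvature is non-negative. The main tool is a local $Tb$ theorem in which harmonic gradients replace constant vectors. We also show that the estimate fails for a diagonal matrix $A_2$ weight on $\R^d$ when $d\ge4$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Kato square root estimate $\|\sqrt{-\dv A\nabla}\,u\|_2\eqsim\|\nabla u\|_2$ on $\R^d$, for bounded, measurable and accretive complex matrices $A$, is a theorem of Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT}. Coefficients that degenerate like a scalar Muckenhoupt weight were treated in \cite{CR,ARR}. Brocchi and Ros\'en \cite{BR24} asked for which scalar weights $\mu$ and matrix weights $W$ one has
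\begin{equation}\label{eq:kato}
 \|\sqrt{-(1/a)\dv A\nabla}\,u\|_{L^2(\mu)}\eqsim\|\nabla u\|_{L^2(W)}
\end{equation}
whenever $a/\mu$ and $W^{-1/2}AW^{-1/2}$ are bounded and accretive. They moved the problem to a manifold $M$ with metric $g=\mu W^{-1}$, on which only the weight $\nu=\mu/\sqrt{\det g}$ remains. Their main result \cite[Theorem 2.4]{BR24} rests on work of Auscher, Morris and Ros\'en \cite{AMR}. It bounds the $H^\infty$ functional calculus of the associated inhomogeneous first-order operators, and so gives the inhomogeneous form of \eqref{eq:kato}. The hypotheses are that $M$ is smooth and complete, with Ricci curvature bounded below and positive injectivity radius, and that $\nu$ is a local $A_2$ weight.

The strongest later result known to us is \cite{BR26}. There $M$ may look locally like a thin cylinder, and homogeneous estimates are proved on products $\R^k\times N$ with $N$ closed, in response to a question of McIntosh about homogeneous estimates on manifolds. Other non-Euclidean results concern bundles of generalised bounded geometry \cite{BM}, Lie groups \cite{BEM}, and doubling spaces with additional cancellation and coercivity hypotheses on the operator \cite{Ban}.

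In this paper we show that volume doubling and the scalar $L^2$ Poincar\'e inequality suffice. Theorem~\ref{thm:main} gives the inhomogeneous estimates if these two conditions hold at small scales, and the homogeneous estimates if they hold at all scales. The coefficients need not be block diagonal. In particular:
\begin{itemize}
\item \cite[Theorem 2.4]{BR24} holds with no assumption on the injectivity radius;
\item \eqref{eq:kato} itself holds if $M$ has non-negative Ricci curvature and $\nu\in A_2(M)$;
\item no smooth structure is needed, so Grushin weights and $\mathrm{RCD}(K,N)$ spaces are covered.
\end{itemize}
As in \cite{BR24,BR26}, our coefficients are pointwise accretive, whereas \cite{AMR} allows a G\aa rding inequality.

We work in the first-order framework of \cite{AKM,AAM}. The usual proof approximates a gradient, on each cube, by a constant vector. In our setting there are no constant vectors to use. We replace them by gradients of harmonic functions, which form an infinite-dimensional space. The new step, in \S\ref{sec:Tb}, is a downward induction on the number of harmonic gradients that are quantitatively independent on a family of cubes. Given $n$ such fields, either every other harmonic gradient approaches their span, or an $(n+1)$-st independent field appears and the induction hypothesis applies.

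Several ideas are borrowed. The induction starts from the dimension bound of Colding and Minicozzi \cite{CM}, in Kleiner's determinant form \cite{Kl}. The search for a maximal independent family is modelled on Cheeger's differentiation theorem \cite{Ch}. The matrix weighted Carleson embedding of Culiuc and Treil \cite{CT} suggested that such an estimate should hold. The final stopping time argument is that of \cite{AHLMT}; see also \cite{Ro}. Square function estimates for harmonic approximation on $\mathrm{RCD}$ spaces appear in \cite{Hy}.

One might hope that \eqref{eq:kato} needs no geometric hypothesis at all, or that Euclidean Muckenhoupt conditions on $\mu$ and $W$ are enough. In \S\ref{sec:counter} we disprove the first statement for $d\ge3$ and the second for $d\ge4$, by transplanting McIntosh's abstract counterexample \cite{Mc}. We do not settle these two statements in lower dimensions, and we do not claim that doubling and the Poincar\'e inequality are necessary.

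\section*{Preliminaries}

\subsection*{Notations}
We write $s\lesssim t$ if $s\le Ct$ with $C$ depending only on the constants in the hypotheses at hand, and $s\eqsim t$ if also $t\lesssim s$. Since $B$ denotes coefficients, open balls are written $\Delta=\Delta(x,r)$, and $\lambda\Delta=\Delta(x,\lambda r)$. The $L^2$ norm on a set $U$ is $\|\cdot\|_U$, the mean of $u$ over $U$ is $u_U$, and functions on $U$ are extended by zero. The Lipschitz functions with compact support in $U$ form $\Lip_c(U)$, and $\Lip u$ is the pointwise Lipschitz constant.

\subsection*{Doubling spaces with a gradient}
Let $X$ be a connected metric space whose closed balls are compact, and let $m$ be a Borel measure that is finite and positive on balls. Fix $0<R\le\operatorname{diam}X$, possibly infinite. Until the end of \S\ref{sec:QE} we assume the following.
\begin{itemize}
\item[(G)] A linear map $\nabla\colon\Lip_c(X)\to L^\infty(X;\C^d)$ is given. It obeys the Leibniz rule, is closable in $L^2$, and satisfies $|\nabla u|\eqsim\Lip u$ almost everywhere.
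\item[(D)] $m(2\Delta)\lesssim m(\Delta)$ for all balls of radius $r<R$.
\item[(P)] For some $\sigma_0\ge1$, all balls of radius $r<R$, all locally integrable $u$ and all upper gradients $g$ of $u$,
\[ \fint_\Delta|u-u_\Delta|\,dm\lesssim r\Big(\fint_{\sigma_0\Delta}g^2\,dm\Big)^{1/2}. \]
\end{itemize}
These conditions improve themselves, by the theorem of Keith and Zhong \cite{KZ} and the Sobolev--Poincar\'e inequality \cite{HK}; for the local versions see \cite[\S5]{BB}. Namely, there are $1<q<2$, $\sigma\ge1$ and $c>0$, depending only on the constants above, such that
\begin{equation}\label{eq:Pq}
 \Big(\fint_\Delta|u-u_\Delta|^2\Big)^{1/2}\lesssim r\Big(\fint_{\sigma\Delta}|\nabla u|^q\Big)^{1/q},\qquad u\in\Lip_c(X),\quad r<cR .
\end{equation}
If (D) and (P) hold for all radii, so does \eqref{eq:Pq}. Condition (P) and the lower bound for $|\nabla u|$ are used only through \eqref{eq:Pq}.

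Put $\lambda=3\sigma$ and $\delta=1/(8\lambda^2)$. A ball is \emph{small} if its radius is at most $c'R$, where the constant $c'$ is so small that (D) and \eqref{eq:Pq} apply to all the dilates of small balls used below. Let $\cM$ be the uncentred maximal operator over these balls. It is of weak type $(1,1)$, and $\cM_qf=\cM(|f|^q)^{1/q}$ is bounded on $L^2$.

\subsection*{Dirac operators and quadratic estimates}
Denote the closure of $\nabla$ again by $\nabla$, and let $\widetilde\nabla u=(u,\nabla u)$. The operators
\[
 D=\begin{bmatrix}0&\nabla^*\\ \nabla&0\end{bmatrix},\qquad
 \widetilde D=\begin{bmatrix}0&\widetilde\nabla^*\\ \widetilde\nabla&0\end{bmatrix}
\]
are self-adjoint in $\cH=L^2(X;\C^{1+d})$ and in $L^2(X;\C^{2+d})$. For real $\eta\in\Lip_c(X)$ and $\phi\in\dom(D)$, the Leibniz rule and duality give
\begin{equation}\label{eq:leibniz}
 D(\eta\phi)=\eta D\phi+\eta'\phi,\qquad \eta'\phi:=(-\langle\phi_2,\nabla\eta\rangle,\ \phi_1\nabla\eta).
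\end{equation}
A bounded measurable matrix function $B$ is \emph{accretive} if $\re\langle B(x)v,v\rangle\gtrsim|v|^2$ for almost every $x$ and all $v$. Then $DB$ and $BD=B(DB)B^{-1}$ are bisectorial, and $\cH=\mathsf{ker}(DB)\oplus\overline{\im(D)}$ topologically \cite[Proposition 3.3]{AAM}. Set
\[ \Theta_t=tDB(I+t^2(DB)^2)^{-1}=\tfrac1{2i}\big((I-itDB)^{-1}-(I+itDB)^{-1}\big). \]
These operators are uniformly bounded. If the quadratic estimate $\int_0^\infty\|\Theta_tf\|^2\,dt/t\lesssim\|f\|^2$ holds for both $B$ and $B^*$, then $DB$ and $BD$ have a bounded $H^\infty$ functional calculus \cite{ADM,AKM}. The same facts hold for $\widetilde D$.

\subsection*{Trees}
A \emph{tree} is a finite family $\cT$ of open sets, called \emph{cubes}, each with a small ball $\Delta_Q$ of radius $r_Q\in\delta^{\mathbb Z}$, such that
\begin{itemize}
\item[(T1)] $\frac12\Delta_Q\subset Q\subset\Delta_Q$;
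\item[(T2)] the balls $\lambda^2\Delta_Q$ of any given radius are disjoint;
\item[(T3)] if $Q'$ meets $Q$ and $r_{Q'}<r_Q$, then $\lambda^2\Delta_{Q'}\subset Q$.
\end{itemize}
Thus two cubes are nested or disjoint, and a proper subcube lies deep inside. The cubes need not cover $X$. Trees are constructed in Appendix~\ref{app:trees}.

We use the dyadic Carleson embedding theorem in the following form. Let $\cF\subset\cT$, and let $\omega$ be a measure that is finite and positive on the cubes of $\cF$. If $\alpha_Q\ge0$ and $\sum_{Q\in\cF,\,Q\subset Q_0}\alpha_Q\le A\,\omega(Q_0)$ for all $Q_0\in\cF$, then
\begin{equation}\label{eq:CET}
 \sum_{Q\in\cF}\alpha_Q\Big(\frac1{\omega(Q)}\int_Q|h|\,d\omega\Big)^2\le4A\int|h|^2\,d\omega .
\end{equation}

\section{Null fields}\label{sec:null}

For a bounded open set $U$ we define three closed subspaces of $L^2(U;\C^{1+d})$:
\begin{align*}
 \mathcal G_U&=\overline{\{(g,\nabla u|_U): g\in L^2(U),\ u\in\Lip_c(X)\}},\\
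 N_U&=\overline{\{(g,\nabla u): g\in L^2(U),\ g_U=0,\ u\in\Lip_c(U)\}},\\
 V_U&=\mathcal G_U\ominus N_U .
\end{align*}
We call the elements of $V_U$ \emph{null fields}. Their first component is constant and their second is a harmonic gradient. If $U'\subset U$, then
\begin{equation}\label{eq:nested}
 N_{U'}\subset N_U,\qquad \mathcal G_U|_{U'}\subset\mathcal G_{U'},\qquad V_U|_{U'}\subset V_{U'} .
\end{equation}
Every $f\in\overline{\im(D)}$ restricts to an element of $\mathcal G_U$. Moreover
\begin{equation}\label{eq:DinN}
 D(\eta\phi)\in N_U\qquad\text{for real }\eta\in\Lip_c(U)\text{ and }\phi\in\dom(D).
\end{equation}
For the second component this follows by approximating $\phi_1$. The first component has mean zero, as one sees by pairing it with a cut-off equal to $1$ near the support of $\eta$.

\begin{lemma}\label{lem:basic}
Let $\Delta$ be a small ball.
\begin{enumerate}
\item[(i)] Every $y\in V_{\lambda\Delta}$ satisfies $(\fint_\Delta|y|^2)^{1/2}\lesssim(\fint_{\lambda\Delta}|y|^q)^{1/q}$.
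\item[(ii)] For each $\varepsilon>0$ we have $\|y\|_\Delta\le\varepsilon\|y\|_{\lambda\Delta}$ on a closed subspace of $V_{\lambda\Delta}$ of codimension at most $n(\varepsilon)$, where $n(\varepsilon)$ does not depend on $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r$ be the radius. Write $y=(c,h)$ with $h=\lim\nabla u_k$ in $L^2(\lambda\Delta)$. By \eqref{eq:Pq}, the functions $u_k-(u_k)_{3\Delta}$ converge in $L^2(3\Delta)$ to a function $u$ that depends linearly and boundedly on $h$. The pair $(u,h)$ inherits \eqref{eq:Pq} on each ball $\Delta'\subset3\Delta$ with $\sigma\Delta'\subset\lambda\Delta$.

Take a real $\chi\in\Lip_c(2\Delta)$ with $\chi=1$ on $\Delta$ and $|\nabla\chi|\lesssim1/r$. The field $h$ is orthogonal to the gradient of $\chi^2(u_k-(u_k)_{3\Delta})$. In the limit this gives $\|\chi h\|\le2\|u\nabla\chi\|$, so
\begin{equation}\label{eq:cacc0}
 \|h\|_\Delta\lesssim r^{-1}\|u\|_{2\Delta}.
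\end{equation}
Now (i) follows from \eqref{eq:Pq} on $3\Delta$.

For (ii), take a maximal $\varepsilon r$-separated subset of $2\Delta$, where $\varepsilon\le1$, and let $\Delta_i$ be the balls of radius $\varepsilon r$ around its points. Their number is bounded in terms of $\varepsilon$, and the overlap of the balls $\sigma\Delta_i$ is bounded independently of $\varepsilon$. If $c=0$ and all $u_{\Delta_i}=0$, then \eqref{eq:Pq} gives $\|u\|_{2\Delta}\lesssim\varepsilon r\|h\|_{\lambda\Delta}$. Use \eqref{eq:cacc0} and rename $\varepsilon$.
\end{proof}

Let $Y_\Delta=\{y\in V_{\lambda\Delta}:\fint_{\lambda\Delta}|y|^2\le1\}$. For fields $e=(e_1,\dots,e_n)$ and $c\in\C^n$ we write $ec=\sum c_ie_i$. The Gram matrix $G_U=\fint_Ue^*e$ satisfies $\langle G_Uc,c\rangle=\fint_U|ec|^2$.

\begin{lemma}\label{lem:compact}
For each $\varepsilon>0$ there are $j_0$ and $\Gamma$, and there is $n_0$ independent of $\varepsilon$, such that the following hold for every small ball $\Delta=\Delta(x,r)$.
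\begin{enumerate}
\item[(i)] There are $y_1,\dots,y_{j_0}\in Y_\Delta$ with $\min_j\|y-y_j\|_\Delta^2\le\varepsilon^2m(\Delta)$ for all $y\in Y_\Delta$.
\item[(ii)] Let $y\in Y_\Delta$, and let $F_\Gamma$ be the union of the balls with centre in $\Delta$ and radius at most $2r$ on which the mean of $|y|^2$ exceeds $\Gamma$. Then $\int_{F_\Gamma}|y|^2\le\varepsilon^2m(\Delta)$.
\item[(iii)] Any $n_0$ fields in $V_{\lambda\Delta}$ satisfy $\det G_\Delta\le2^{-n_0}\det G_{\lambda\Delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply Lemma~\ref{lem:basic}(ii) with a small multiple of $\varepsilon$, and take a fine net in the part of $Y_\Delta$ orthogonal to the resulting subspace.

For (ii), note that the means of $|y|^2$ over balls with centre in $\Delta$ and radius in $[2r/5,2r]$ are at most a constant $\Gamma_0$. Let $s>\Gamma_0$. Dilating repeatedly by $5$, we enlarge each ball in the definition of $F_s$ to a ball $\Delta'$ of radius less than $2r/5$ such that the mean exceeds $s$ on $\Delta'$ but not on $5\Delta'$. Since $\lambda\Delta'\subset\lambda\Delta$, Lemma~\ref{lem:basic}(i) shows that $\Psi:=\cM_q(1_{\lambda\Delta}y)^2>c_1s$ on $\Delta'$, for a constant $c_1>0$. The $5r$-covering lemma gives $\int_{F_s}|y|^2\lesssim s\,m(\{\Psi>c_1s\})$. As $F_s$ decreases with $s$,
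\[
 \log(\Gamma/\Gamma_0)\int_{F_\Gamma}|y|^2\le\int_{\Gamma_0}^\Gamma\int_{F_s}|y|^2\,dm\,\frac{ds}s\lesssim\int\Psi\lesssim m(\Delta).
\]
Choose $\Gamma$ large.

For (iii), let $C_1$ bound $m(\lambda\Delta)/m(\Delta)$. Put $\varepsilon_1=1/(2C_1)$ and $n_0=2n(\varepsilon_1)$. We may assume that $G_{\lambda\Delta}$ is invertible. The eigenvalues of $\int_\Delta e^*e$ relative to $\int_{\lambda\Delta}e^*e$ are at most $1$. By Lemma~\ref{lem:basic}(ii) and the min-max principle, at least half of them are at most $\varepsilon_1^2$. Hence $\det G_\Delta\le(C_1\varepsilon_1)^{n_0}\det G_{\lambda\Delta}$.
\end{proof}

\section{A local \texorpdfstring{$Tb$}{Tb} theorem for null fields}\label{sec:Tb}

Fix a tree $\cT$, and let $\Pi_Qf$ be the orthogonal projection of $f|_Q$ onto $V_Q$. By \eqref{eq:nested}, these projections behave like conditional expectations.

\begin{theorem}\label{thm:Tb}
Let $T_Q\colon V_Q\to\cH$, $Q\in\cT$, be linear maps with $\|T_Q\|\le C_0$. Assume that for each $Q_0\in\cT$ and $y\in V_{Q_0}$ there is $b\in L^2(Q_0;\C^{1+d})$ with
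\begin{equation}\label{eq:test}
 \Pi_{Q_0}b=y,\qquad \|b\|^2+\sum_{Q\subset Q_0}\|T_Q\Pi_Qb\|^2\le C_0\|y\|^2 .
\end{equation}
Then $\sum_{Q\in\cT}\|T_Q\Pi_Qf\|^2\lesssim\|f\|^2$ for all $f\in\cH$, with a constant independent of $\cT$.
\end{theorem}

For $\cF\subset\cT$, let $K(\cF)$ be the least constant with $\sum_{Q\in\cF}\|T_Q\Pi_Qf\|^2\le K(\cF)\|f\|^2$. It is finite and subadditive in $\cF$.

\begin{define}
An \emph{$n$-frame} is a bounded open set $U$ together with fields $e_1,\dots,e_n\in V_U$. For $\kappa>0$, a cube $Q$ is \emph{$\kappa$-regular} for the frame if
\[ 2\Delta_Q\subset U,\qquad G_Q\ge\kappa I,\qquad G_{2\Delta_Q}\le\kappa^{-1}I . \]
\end{define}

We prove the following statement for $n=n_0,n_0-1,\dots,0$.
\begin{itemize}
\item[$(\mathrm H_n)$] For each $\kappa>0$ there is $C(n,\kappa)$ such that the family $\cR$ of $\kappa$-regular cubes of any $n$-frame has $K(\cR)\le C(n,\kappa)$.
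\end{itemize}
Here $C(n,\kappa)$ may also depend on $C_0$ and on the constants of $X$, but not on the tree or the frame. All cubes are regular for the empty frame on a large set, so $(\mathrm H_0)$ is Theorem~\ref{thm:Tb}.

\begin{lemma}\label{lem:start}
$(\mathrm H_{n_0})$ holds.
\end{lemma}

\begin{proof}
Let $Q'\subsetneq Q$ be regular, and let $j$ be the largest integer with $\lambda^jr_{Q'}\le r_Q$. Then $\lambda^j\Delta_{Q'}\subset2\Delta_Q$, and these two balls have comparable measure. Applying Lemma~\ref{lem:compact}(iii) $j$ times gives
\[ \kappa^{n_0}\lesssim\det G_{\Delta_{Q'}}\le2^{-jn_0}\det G_{\lambda^j\Delta_{Q'}}\lesssim2^{-jn_0}\kappa^{-n_0}. \]
So $j$ is bounded in terms of $\kappa$. Hence each point lies in a bounded number of regular cubes, which bounds $K(\cR)$.
\end{proof}

From now on fix $n<n_0$, an $n$-frame $e$ and $\kappa>0$, and assume $(\mathrm H_{n+1})$. Implicit constants may depend on $n$ and $\kappa$. For $Q\in\cR$ we have $G_Q\eqsim I$. Let $P_Qf$ be the orthogonal projection of $f|_Q$ onto the span of the fields $e_i|_Q$, a subspace of $V_Q$. Then
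\[
 T_QP_Qf=\gamma_Q\,\xi_Q(f),\qquad\text{where}\quad \xi_Q(f)=\fint_Qe^*f\in\C^n,\quad \gamma_Qc=T_Q(eG_Q^{-1}c).
\]
If $n=0$, then $P_Q=0$. If $n\ge1$, let $d\omega=|e|^2\,dm$ with $|e|^2=\sum|e_i|^2$, so that $\omega(Q)\eqsim m(Q)$ on $\cR$.

\begin{lemma}\label{lem:embed}
Let $n\ge1$ and $\cF\subset\cR$. If $\sum_{Q\in\cF,\,Q\subset Q_0}\|\gamma_Q\|^2\le A\,\omega(Q_0)$ for all $Q_0\in\cF$, then $\sum_{Q\in\cF}\|T_QP_Qf\|^2\lesssim A\|f\|^2$. The hypothesis always holds with some $A\lesssim K(\cF)$.
\end{lemma}

\begin{proof}
Let $h=|f|/|e|$ where $e\ne0$. Then $|\xi_Q(f)|\lesssim\omega(Q)^{-1}\int_Qh\,d\omega$ and $\int h^2d\omega\le\|f\|^2$, so \eqref{eq:CET} gives the first claim. The second follows from $\|\gamma_Q\|^2\lesssim\sum_i\|T_Q\Pi_Q(1_{Q_0}e_i)\|^2$ for $Q\subset Q_0$.
\end{proof}

The next proposition takes the place of the usual principal part approximation.

\begin{prop}\label{prop:ppa}
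We have $\sum_{Q\in\cR}\|T_Q(\Pi_Q-P_Q)f\|^2\lesssim\|f\|^2$ for all $f\in\cH$.
\end{prop}

\begin{proof}
We use Lemma~\ref{lem:compact} with an $\varepsilon$ that is fixed in Step 2 and depends only on the constants of $X$.

\emph{Step 1: the stopping rule.} Let $S\in\cR$, and let $Q'$ range over the maximal regular cubes strictly contained in $S$. For each $Q'$ take the fields $y_1,\dots,y_{j_0}\in Y_{\Delta_{Q'}}$ of Lemma~\ref{lem:compact}(i). Call a regular cube $Q\subset Q'$ \emph{active} if, for some $j$,
\begin{equation}\label{eq:active}
 \fint_Q|y_j-P_Qy_j|^2>\varepsilon^2\qquad\text{and}\qquad\fint_{2\Delta_Q}|y_j|^2\le\Gamma .
\end{equation}
Let $\ch(S)$ consist of the maximal cubes among the regular, inactive cubes strictly contained in $S$. Let $\mathcal C(S)$ consist of the regular cubes $Q\subset S$ that are contained in no cube of $\ch(S)$. Every cube of $\mathcal C(S)$ other than $S$ is active.

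Suppose that \eqref{eq:active} holds, and let $\alpha^2=\fint_Q|ec+c'y_j|^2$. Then $\varepsilon|c'|\le\alpha$, and $\sqrt\kappa\,|c|\le\alpha+C\sqrt\Gamma\,|c'|$. So $Q$ is $\kappa'$-regular for the $(n+1)$-frame $(e,y_j)$ on $U\cap\lambda\Delta_{Q'}$, where $\kappa'$ depends only on $\kappa$ and the constants of $X$. Apply $(\mathrm H_{n+1})$ to $1_{Q'}f$ for each $j$, and sum over the disjoint cubes $Q'$. This gives $K(\mathcal C(S))\le C_0^2+j_0\,C(n+1,\kappa')$. By Lemma~\ref{lem:embed},
\begin{equation}\label{eq:corona}
 \sum_{Q\in\mathcal C(S)}\|T_Q(\Pi_Q-P_Q)g\|^2\lesssim\|g\|^2,\qquad g\in\cH .
\end{equation}

\emph{Step 2: decay at the stopping cubes.} We claim that
\begin{equation}\label{eq:decay}
 \sum_{S'\in\ch(S)}\|y-P_{S'}y\|_{S'}^2\le\tfrac14\|y\|_S^2,\qquad y\in V_S .
\end{equation}
Fix $Q'$ and write $\Delta=\Delta_{Q'}$. For a given $j$, each $S'\in\ch(S)$ inside $Q'$ violates one of the two conditions in \eqref{eq:active}. The cubes violating the first contribute at most $\varepsilon^2m(\Delta)$ to $\sum\|y_j-P_{S'}y_j\|_{S'}^2$. The others lie in the set $F_\Gamma$ of $y_j$, so they too contribute at most $\varepsilon^2m(\Delta)$. By Lemma~\ref{lem:compact}(i) and homogeneity,
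\[
 \sum_{S'\subset Q'}\|y-P_{S'}y\|_{S'}^2\le6\varepsilon^2m(\Delta)\fint_{\lambda\Delta}|y|^2,\qquad y\in V_{\lambda\Delta}.
\]
Now let $y\in V_S$. Since $\lambda^2\Delta\subset S$, Lemma~\ref{lem:basic}(i) bounds the right side by $C\varepsilon^2\int_{Q'}\cM_q(1_Sy)^2$. Summing over $Q'$ gives $C'\varepsilon^2\|y\|_S^2$, where $C'$ depends only on the constants of $X$. Choosing $C'\varepsilon^2\le1/4$ proves \eqref{eq:decay}.

\emph{Step 3: summation.} Start from the maximal regular cubes and apply $\ch$ repeatedly. This produces a family $\mathcal S$ such that the sets $\mathcal C(S)$, $S\in\mathcal S$, partition $\cR$. Put
\[
 h_S=1_Sf-\Pi_Sf,\qquad d_S=h_S-\sum_{S'\in\ch(S)}h_{S'},\qquad z_S=(\Pi_S-P_S)f .
\]
By \eqref{eq:nested}, $h_{S'}$ is the orthogonal projection of $h_S|_{S'}$ onto $V_{S'}^\perp$. Hence $\|d_S\|^2=\|h_S\|^2-\sum_{S'}\|h_{S'}\|^2$, and by telescoping $\sum_S\|d_S\|^2\le\|f\|^2$. Next let
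\[ g_S=z_S+d_S=1_Sf-P_Sf-\sum_{S'\in\ch(S)}h_{S'} . \]
On $S'$ this equals $\Pi_{S'}f-P_Sf$, so $z_{S'}=g_S-P_{S'}g_S$ there. By \eqref{eq:decay},
\[ \sum_{S'\in\ch(S)}\|z_{S'}\|^2\le\tfrac12\|z_S\|^2+2\|d_S\|^2 . \]
The maximal cubes contribute at most $\|f\|^2$ to the finite sum $\sum_S\|z_S\|^2$. Therefore $\sum_S\|z_S\|^2\le6\|f\|^2$, and $\sum_S\|g_S\|^2\lesssim\|f\|^2$.

Finally let $Q\in\mathcal C(S)$. Each $S'\in\ch(S)$ is contained in $Q$ or disjoint from it, so $\Pi_Qh_{S'}=P_Qh_{S'}=0$. Also $(\Pi_Q-P_Q)P_Sf=0$. Thus $(\Pi_Q-P_Q)f=(\Pi_Q-P_Q)g_S$. Apply \eqref{eq:corona} to $g_S$ and sum over $S$.
\end{proof}

\begin{prop}\label{prop:carleson}
If $n\ge1$, then $\sum_{Q\in\cR,\,Q\subset Q_0}\|\gamma_Q\|^2\lesssim\omega(Q_0)$ for all $Q_0\in\cR$.
\end{prop}

\begin{proof}
Let $v_Q$ be a unit eigenvector of $\gamma_Q^*\gamma_Q$ for the largest eigenvalue. Then $\|\gamma_Q\xi\|\ge\|\gamma_Q\|\,|\langle\xi,v_Q\rangle|$ for all $\xi\in\C^n$. For a small $\vartheta>0$, chosen below, finitely many families $\cR_v=\{Q\in\cR:|v_Q-v|\le\vartheta\}$ with $|v|=1$ cover $\cR$. Passing to maximal subcubes, we see that it suffices to prove the estimate for one $\cR_v$ and for $Q_0\in\cR_v$.

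Apply \eqref{eq:test} to $y=eG_{Q_0}^{-1}v$. Then $\xi_{Q_0}(b)=v$ and $\|b\|^2\lesssim m(Q_0)$. By \eqref{eq:test} and Proposition~\ref{prop:ppa},
\begin{equation}\label{eq:testb}
 \sum_{Q\in\cR,\,Q\subset Q_0}\|\gamma_Q\xi_Q(b)\|^2\lesssim\omega(Q_0).
\end{equation}
Let $Q_k$ be the maximal cubes of $\cR_v$ in $Q_0$ for which $\re\langle\xi_Q(b),v\rangle<1/2$ or $\fint_Q|b|^2>A$, and let $E=Q_0\setminus\bigcup Q_k$. Split the integral
\[ m(Q_0)=\re\int_{Q_0}\langle e^*b,v\rangle\,dm \]
accordingly. The cubes of the first kind contribute at most $m(Q_0)/2$. The remaining cubes $Q_k$ have total $\omega$-measure $\lesssim m(Q_0)/A$. By Cauchy--Schwarz they contribute at most $m(Q_0)/4$, once $A$ is fixed large enough. Hence $m(Q_0)/4\le\omega(E)^{1/2}\|b\|$. It follows that $\sum\omega(Q_k)\le(1-\tau)\omega(Q_0)$ with $\tau\gtrsim1$.

Let $Q\in\cR_v$ lie in $Q_0$ but in no $Q_k$. Then $|\xi_Q(b)|\le C\sqrt A$, so $|\langle\xi_Q(b),v_Q\rangle|\ge1/4$ if we take $\vartheta=1/(4C\sqrt A)$. By \eqref{eq:testb}, the sum of $\|\gamma_Q\|^2$ over these cubes is $\lesssim\omega(Q_0)$. Repeat the argument in each $Q_k$ and sum the geometric series.
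\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Tb}]
Write $\Pi_Q=(\Pi_Q-P_Q)+P_Q$. Propositions~\ref{prop:ppa} and~\ref{prop:carleson}, with Lemma~\ref{lem:embed}, show that $(\mathrm H_{n+1})$ implies $(\mathrm H_n)$. Lemma~\ref{lem:start} starts the induction.
\end{proof}

\section{Quadratic estimates and matrix degenerate operators}\label{sec:QE}

Fix bounded accretive coefficients $B$ and a tree $\cT$. Let $E_Q$ be the orthogonal projection onto $N_Q$. By the Lax--Milgram lemma there is a unique $E_Q^Bf\in N_Q$ such that $B(f-E_Q^Bf)\perp N_Q$, and $\|E_Q^Bf\|\lesssim\|f\|_Q$. For $f\in\im(D)$ we write $D^{-1}f$ for its preimage in $\overline{\im(D)}$.

\begin{lemma}\label{lem:potential}
For $Q\in\cT$ we have $N_Q\subset\im(D)$, and $\|D^{-1}f\|\lesssim r_Q\|f\|$ for $f\in N_Q$. Moreover
\begin{equation}\label{eq:free}
 \sum_{Q\in\cT}r_Q^{-2}\|D^{-1}E_Qf\|^2\lesssim\|f\|^2,\qquad f\in\cH .
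\end{equation}
\end{lemma}

\begin{proof}
Since $X$ is connected and $\Delta_Q$ is small, $3\Delta_Q\setminus\Delta_Q$ contains a ball of radius $r_Q$. So \eqref{eq:Pq} on $3\Delta_Q$ gives $\|u\|\lesssim r_Q\|\nabla u\|$ for $u\in\Lip_c(Q)$. Let $f=(g,\nabla u)$ be as in the definition of $N_Q$, and let $\psi\in\dom(D)$. Then
\[
 |\langle f,\psi\rangle|=|\langle g,\psi_1-(\psi_1)_{\Delta_Q}\rangle+\langle u,\nabla^*\psi_2\rangle|\lesssim r_Q\|f\|\,\|D\psi\|_{\sigma\Delta_Q}.
\]
This bound extends to all $f\in N_Q$.

Let $\mathcal N_j$ be the orthogonal sum of the spaces $N_Q$ over the maximal cubes with $r_Q\le\delta^j$. These spaces decrease with $j$ and are eventually zero. Split $f\in\mathcal N_j$ according to the radius of the cubes. By (T2),
\[ |\langle f,\psi\rangle|\lesssim\sum_{i\ge j}\delta^i\|f\|\,\|D\psi\|\lesssim\delta^j\|f\|\,\|D\psi\| . \]
As $D$ is self-adjoint, the Riesz representation theorem gives $f\in\im(D)$ and $\|D^{-1}f\|\lesssim\delta^j\|f\|$. This proves the first assertion.

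For $f\in\cH$, let $f_j$ be its orthogonal projection onto $\mathcal N_j\ominus\mathcal N_{j+1}$. If $r_Q=\delta^k$, then $E_Qf=\sum_{j\ge k}1_Qf_j$, and $1_Qf_j\in\mathcal N_j$ for $j\ge k$. Hence
\[ r_Q^{-2}\|D^{-1}E_Qf\|^2\lesssim\Big(\sum_{j\ge k}\delta^{j-k}\|f_j\|_Q\Big)^2\lesssim\sum_{j\ge k}\delta^{j-k}\|f_j\|_Q^2 . \]
Summing over $Q$ gives \eqref{eq:free}.
\end{proof}

\begin{prop}\label{prop:dyadic}
For $f\in\overline{\im(D)}$ we have $\sum_{Q\in\cT}r_Q^{-2}\|D^{-1}E_Q^Bf\|^2\lesssim\|f\|^2$.
\end{prop}

\begin{proof}
Define $T_Qy=r_Q^{-1}D^{-1}E_Q^By$. By Lemma~\ref{lem:potential}, $\|T_Q\|\lesssim1$. If $f|_Q\in\mathcal G_Q$, then $f|_Q=\Pi_Qf+E_Qf$. Since $E_Q^B$ is the identity on $N_Q$,
\begin{equation}\label{eq:split}
 r_Q^{-1}D^{-1}E_Q^Bf=T_Q\Pi_Qf+r_Q^{-1}D^{-1}E_Qf .
\end{equation}
Given $y\in V_{Q_0}$, take $b=y-E_{Q_0}^By\in\mathcal G_{Q_0}$. Then $\Pi_{Q_0}b=y$ and $\|b\|\lesssim\|y\|$, and $E_Q^Bb=0$ for all $Q\subset Q_0$. So \eqref{eq:split} and \eqref{eq:free}, applied to $b$, verify \eqref{eq:test}. The claim now follows from Theorem~\ref{thm:Tb}, \eqref{eq:split} and \eqref{eq:free}.
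\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $X$ be a connected metric space whose closed balls are compact, and assume \textup{(G)}, \textup{(D)} and \textup{(P)}. Let $B$ and $\widetilde B$ be bounded accretive matrix functions of sizes $1+d$ and $2+d$.
\begin{enumerate}
\item[(i)] For all $f\in\cH$,
\[ \int_0^R\|tDB(I+t^2(DB)^2)^{-1}f\|^2\,\frac{dt}t\lesssim\|f\|^2 . \]
\item[(ii)] The operators $\widetilde D\widetilde B$ and $\widetilde B\widetilde D$ satisfy quadratic estimates and have a bounded $H^\infty$ functional calculus.
\item[(iii)] If \textup{(D)} and \textup{(P)} hold for all radii, the same is true of $DB$ and $BD$.
\end{enumerate}
The bounds depend only on the constants in \textup{(G)}, \textup{(D)}, \textup{(P)} and on the upper and accretivity bounds of the coefficients, and in \textup{(ii)} also on $R$.
\end{theorem}

\begin{proof}
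(i) Since $\Theta_t$ vanishes on $\mathsf{ker}(DB)$, we may assume $f\in\overline{\im(D)}$. For each small radius $r=\delta^k$ choose a maximal $r/8$-separated set $\{x_{k,i}\}_i$ in $X$, and let
\[
 \beta_{k,i}=\inf\big\{r^{-1}\|\phi\|:\ \phi\in\dom(D),\ B(f-D\phi)\perp N_{\Delta(x_{k,i},r/2)}\big\}.
\]
By (D), the pairs $(k,i)$ can be divided into a bounded number of classes so that, within a class, points with the same $k$ are $4\lambda^2\delta^k$-separated. By Lemma~\ref{lem:tree}, any finite set of balls $\Delta(x_{k,i},\delta^k)$ from one class comes from a tree. For the corresponding cube $Q$, the function $\phi=D^{-1}E_Q^Bf$ competes in the infimum. So Proposition~\ref{prop:dyadic} gives $\sum_{k,i}\beta_{k,i}^2\lesssim\|f\|^2$. It now suffices to prove
\begin{equation}\label{eq:patch}
 \|\Theta_tf\|^2\lesssim\sum_i\beta_{k,i}^2,\qquad \delta^{k+1}<t\le\delta^k .
\end{equation}
Indeed, the remaining $t<R$ form a set of bounded $dt/t$-measure.

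We need a Caccioppoli inequality. Suppose that $\phi\in\dom(D)$ and $B(f_0-D\phi)\perp N_U$, and let $\chi\in\Lip_c(U)$ be real. By \eqref{eq:DinN} we may test against $D(\chi^2\phi)=\chi(\chi D\phi+2\chi'\phi)$. Accretivity then gives
\begin{equation}\label{eq:cacc}
 \|\chi D\phi\|\lesssim\|\chi f_0\|+\|\chi'\phi\| .
\end{equation}

Fix $k$ and drop it from the notation. Let $\phi_i$ be competitors for $\beta_i$ with $\sum\|\phi_i\|^2<\infty$, and let $\Delta_i=\Delta(x_i,r/4)$. Apply \eqref{eq:cacc} to $\phi_i$ with $f_0=f$, and to $\phi_i-\phi_j$ with $f_0=0$. This yields
\begin{equation}\label{eq:cacc2}
 \sum_i\|D\phi_i\|_{\Delta_i}^2<\infty,\qquad \|D(\phi_i-\phi_j)\|_{\Delta_i\cap\Delta_j}\lesssim r^{-1}(\|\phi_i\|+\|\phi_j\|).
\end{equation}
Let $\eta_i\in\Lip_c(\Delta_i)$ be a partition of unity with $|\nabla\eta_i|\lesssim1/r$. For $g\in\cH$ set $\psi=(I+t^2(B^*D)^2)^{-1}g$ and $\zeta=B^*D\psi$. Both lie in $\dom(D)$, and
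\[ \langle\Theta_tf,g\rangle=t\langle Bf,D\psi\rangle,\qquad \|\psi\|+t\|\zeta\|+t^2\|D\zeta\|\lesssim\|g\| . \]
By \eqref{eq:DinN} and \eqref{eq:leibniz},
\begin{align*}
 \langle Bf,D\psi\rangle&=\sum_i\langle BD\phi_i,D(\eta_i\psi)\rangle\\
 &=\sum_i\langle\phi_i,D(\eta_i\zeta)\rangle+\sum_{i,j}\langle\eta_jBD(\phi_i-\phi_j),\eta_i'\psi\rangle .
\end{align*}
In the last step we used $\sum_j\eta_j=1$ and $\sum_i\eta_i'=0$. All sums converge absolutely by \eqref{eq:cacc2} and bounded overlap. The same two facts bound the right side by $Cr^{-2}(\sum\|\phi_i\|^2)^{1/2}\|g\|$. Taking the infimum over the $\phi_i$ proves \eqref{eq:patch}.

(ii) The gradient $u\mapsto(0,\nabla u)$ also satisfies (G). Its Dirac operator $D_0$ differs from $\widetilde D$ by a bounded operator. By the resolvent identity, the operators $\Theta_t$ for $\widetilde D\widetilde B$ and for $D_0\widetilde B$ differ by $O(t)$ in norm. So (i) controls the integral over $t<\min(R,1)$.

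Since $\|\widetilde\nabla u\|\ge\|u\|$, the range of $\widetilde D$ is closed, and each $f$ in it equals $\widetilde D\phi$ with $\|\phi\|\le\|f\|$. Then
\[ \Theta_tf=t^{-1}\big(I-(I+t^2(\widetilde D\widetilde B)^2)^{-1}\big)\widetilde B^{-1}\phi \]
has norm $\lesssim\|f\|/t$, which controls the remaining $t$. The argument applies equally to $\widetilde B^*$.

(iii) Take $R=\operatorname{diam}X$. If $R=\infty$, apply (i) to $B$ and $B^*$. Otherwise \eqref{eq:Pq} gives $\|u-u_X\|\lesssim R\|\nabla u\|$. So $\im(D)$ is closed and $\|D^{-1}f\|\lesssim R\|f\|$. As in (ii), $\|\Theta_tf\|\lesssim R\|f\|/t$, which controls $t>R$.
\end{proof}

\begin{cor}\label{cor:kato}
Let $a$, $A$ and $\widetilde A$ be bounded and accretive, of sizes $1$, $d$ and $1+d$. Under the hypotheses of Theorem~\ref{thm:main},
\[ \big\|(a^{-1}\widetilde\nabla^*\widetilde A\widetilde\nabla)^{1/2}u\big\|\eqsim\|u\|+\|\nabla u\| . \]
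If \textup{(D)} and \textup{(P)} hold for all radii, then also $\|(a^{-1}\nabla^*A\nabla)^{1/2}u\|\eqsim\|\nabla u\|$. In both cases the square root has domain $\dom(\nabla)$.
\end{cor}

\begin{proof}
For $B=\diag(a^{-1},A)$, the first diagonal block of $(BD)^2$ is $a^{-1}\nabla^*A\nabla$. By Theorem~\ref{thm:main}(iii), $\operatorname{sgn}(BD)$ is a bounded involution on $\overline{\im(BD)}$. Apply $\sqrt{(BD)^2}=\operatorname{sgn}(BD)BD$ to $(u,0)$. For the inhomogeneous estimate use $\widetilde B=\diag(a^{-1},\widetilde A)$ and Theorem~\ref{thm:main}(ii).
\end{proof}

We turn to manifolds. Recall that $\nu\in A_2^R(M)$ if $\fint_\Delta\nu\,dy\,\fint_\Delta\nu^{-1}dy$ is bounded over the balls of radius less than $R$, and that $A_2(M)=A_2^\infty(M)$.

\begin{cor}\label{cor:ricci}
Let $M$ be a complete connected Riemannian manifold, and let $dm=\nu\,dy$. If the Ricci curvature is bounded below and $\nu\in A_2^R(M)$ for some $R>0$, then Theorem~\ref{thm:main}\textup{(ii)} applies to $M$. If the Ricci curvature is non-negative and $\nu\in A_2(M)$, then Theorem~\ref{thm:main}\textup{(iii)} applies.
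\end{cor}

\begin{proof}
Condition (G) holds for the Riemannian gradient, written in a measurable orthonormal frame. By the Bishop--Gromov inequality and Buser's inequality \cite{Bu}, the measure $dy$ is doubling and
$\fint_\Delta|u-u_\Delta|\,dy\lesssim r\fint_{2\Delta}|\nabla u|\,dy$. This holds for bounded radii in the first case and for all radii in the second. The $A_2$ condition gives
\[ \fint_\Delta|h|\,dy\lesssim\Big(\fint_\Delta|h|^2\,dm\Big)^{1/2}. \]
Taking $h=1_{\frac12\Delta}$ yields (D). Let $g$ be an upper gradient of $u$, and let $c$ be the unweighted mean of $u$ on $\Delta$. Telescoping over balls that shrink to $x$ gives
\[ |u(x)-c|\lesssim r\,\cM(1_{5\Delta}g^2)(x)^{1/2}\qquad\text{for almost every }x\in\Delta, \]
where $\cM$ is taken with respect to $m$. The weak type $(1,1)$ bound and Kolmogorov's inequality now give (P), after decreasing $R$ by a fixed factor.
\end{proof}

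The proof used curvature only to get doubling and the $L^1$ Poincar\'e inequality for $dy$. It therefore also gives the homogeneous estimates on the cylinders $\R^k\times N$ of \cite{BR26}.

\begin{cor}\label{cor:matrix}
Let $\Omega\subset\R^d$ be open and connected, and let $\mu,W\in A_2^{\mathrm{loc}}(\Omega)$ in the sense of \cite{BR24}. Let $\rho\colon\Omega\to M$ be a $W^{1,1}_{\mathrm{loc}}$ homeomorphism onto a complete smooth Riemannian manifold whose metric pulls back to $g=\mu W^{-1}$. Assume that $\nu=\mu/\sqrt{\det g}$ lies in $A_2^{\mathrm{loc}}(M)$, and that $\nu\,dy$ satisfies \textup{(D)} and \textup{(P)} for some $R>0$. Let
\[
 \widetilde D=\begin{bmatrix}0&I&-(1/\mu)\dv W\\ I&0&0\\ \nabla&0&0\end{bmatrix}\quad\text{on }L^2(\mu)\oplus L^2(\mu)\oplus L^2(W),
\]
and let $\widetilde B$ be a multiplication operator that is bounded and accretive on this space. Then $\widetilde B\widetilde D$ and $\widetilde D\widetilde B$ satisfy quadratic estimates and have a bounded $H^\infty$ functional calculus. If \textup{(D)} and \textup{(P)} hold for all radii, the same is true of the homogeneous operators, and \eqref{eq:kato} holds.
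\end{cor}

\begin{proof}
By \cite[Lemmas 2.1 and 2.3]{BR24}, pullback by $\rho$ is unitary and intertwines these Dirac operators with those of $(M,\nu\,dy)$, domains included. It takes bounded accretive multipliers to bounded accretive multipliers. The weighted Sobolev space on $M$ is the closure of $\Lip_c(M)$, by completeness and mollification \cite[Appendix B]{BR24}. Apply Theorem~\ref{thm:main} and Corollary~\ref{cor:kato}.
\end{proof}

By Corollary~\ref{cor:ricci}, the assumptions on $\nu\,dy$ hold if the Ricci curvature is bounded below and $\nu\in A_2^R(M)$. This is \cite[Theorem 2.4]{BR24} without the injectivity radius. We end the section with two examples that are not smooth Riemannian manifolds.

\begin{example}
On $\R^2$ let $\mu=1$ and $W=\diag(1,x_1^{2k})$, where $k\ge1$ is an integer. Use the gradient $(\partial_1u,x_1^k\partial_2u)$ and its control distance. Then (D) and (P) hold for all radii, by \cite[\S11]{HK} and dilation invariance. So \eqref{eq:kato} holds, although $W^{-1}$ is not locally integrable.
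\end{example}

\begin{example}
On a complete doubling space with the Poincar\'e inequality (P), Cheeger's differential \cite{Ch} satisfies (G); for closability see \cite{FHK}. So Corollary~\ref{cor:kato} holds on all such spaces. By the Bishop--Gromov inequality and \cite{Ra}, the inhomogeneous estimate holds on every $\mathrm{RCD}(K,N)$ space with $N<\infty$, and the homogeneous one holds when $K\ge0$.
\end{example}

\section{A matrix \texorpdfstring{$A_2$}{A2} counterexample}\label{sec:counter}

In this section $\mu=a=1$ and $0<\varepsilon\le1/2$. Given a continuous matrix weight $W$ on $\R^d$ and a measurable complex function $\theta$ with $|\theta|\le\varepsilon$, set
\[
 \mathfrak a(u,\phi)=\int(1+\theta)\langle W\nabla u,\nabla\phi\rangle\,dx,\qquad
 \|\phi\|_W^2=\int\big(|\phi|^2+\langle W\nabla\phi,\nabla\phi\rangle\big)\,dx .
\]
Let $L=-\dv(1+\theta)W\nabla$ be the operator in $L^2(\R^d)$ associated with the closure of $\mathfrak a$ from $\Lip_c(\R^d)$.

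\begin{theorem}\label{thm:counter}
Let $d\ge3$. There are a continuous diagonal weight $W$, with $W^{-1}$ a complete metric, and a function $\theta$ with $|\theta|\le\varepsilon$, for which $\|\sqrt L\,u\|\lesssim\|u\|_W$ fails. If $d\ge4$, the diagonal entries of $W$ can be taken in $A_2(\R^d)$, so that $W$ is a matrix $A_2$ weight.
\end{theorem}

For a maximal accretive operator we have $\|\sqrt{I+L}-\sqrt L\|\le1$, by von Neumann's inequality. So we may work with $\sqrt{I+L}$. The first lemma is a form of McIntosh's example \cite{Mc}.

\begin{lemma}\label{lem:mc}
For every $C\ge1$ there are a diagonal matrix $\Lambda\ge I$, a real symmetric matrix $H$ with $\|H\|\le1$, a complex number $z$ with $|z|=\varepsilon$ and a vector $\xi\in\C^n$ such that $\sL=\Lambda(I+zH)\Lambda$ satisfies $|\sqrt{I+\sL}\,\xi|>C|\Lambda\xi|$.
\end{lemma}

\begin{proof}
Use $2\times2$ blocks indexed by $1\le j,k\le p$. Let $H_{jj}=0$, let
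\[ H_{jk}=\frac1{\pi(j-k)}\begin{bmatrix}0&1\\-1&0\end{bmatrix}\quad(j\ne k), \]
and let $\Lambda_{jj}=s^jI$ with $s>1$. Hilbert's inequality gives $\|H\|\le1$. The matrix $\sqrt\sL$ is holomorphic in $|z|<1$, and its derivative $Y$ at $0$ solves $Y\Lambda+\Lambda Y=\Lambda H\Lambda$. So $Y\Lambda^{-1}$ has the blocks $s^j(s^j+s^k)^{-1}H_{jk}$.

As $s\to\infty$, this matrix tends to the lower triangular part of $H$. Testing on constant vectors shows that this part has norm at least $(\log p-1)/\pi$. By Cauchy's estimate, $\max_{|z|=\varepsilon}\|\sqrt\sL\,\Lambda^{-1}\|>C+1$ for suitable large $p$ and $s$.
\end{proof}

Let $0<\eta\le1$. We call $(W,\theta,J)$ an \emph{$\eta$-model} of $\sL$ if $J\colon\C^n\to\Lip_c(\R^d)$ is linear and, for all $\xi\in\C^n$ and $\phi\in\Lip_c(\R^d)$,
\begin{equation}\label{eq:model}
 \begin{gathered}
 \|J\xi\|\ge\tfrac12|\xi|,\qquad\|J\xi\|_W\le(2+\eta)|\Lambda\xi|,\\
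 |\mathfrak a(J\xi,\phi)-\langle J\sL\xi,\phi\rangle|\le\eta|\xi|\,\|\phi\|_W .
 \end{gathered}
\end{equation}
We require this with $\|\phi\|_W$ computed only over some bounded set $O$ that contains the supports of all $J\xi$. Then $W$ and $\theta$ may be changed freely outside $O$.

\begin{lemma}\label{lem:transfer}
If the matrix $\sL$ of Lemma~\ref{lem:mc} has an $\eta$-model with $\eta\le1/(2C)$, then $\|\sqrt{I+L}\,u\|\ge(C/8)\|u\|_W$ for some $u\ne0$.
\end{lemma}

\begin{proof}
Take $\xi$ from Lemma~\ref{lem:mc}. Put $\zeta=\sqrt{I+\sL}\,\xi$ and $u=(I+L)^{-1/2}J\zeta$. For $s>0$ let
\[ \zeta_s=(1+s^2+\sL)^{-1}\zeta,\qquad u_s=(1+s^2+L)^{-1}J\zeta-J\zeta_s . \]
For all $\phi$ in the form domain,
\[ (1+s^2)\langle u_s,\phi\rangle+\mathfrak a(u_s,\phi)=\langle J\sL\zeta_s,\phi\rangle-\mathfrak a(J\zeta_s,\phi). \]
Taking $\phi=u_s$ gives $\|u_s\|_W\le2\eta|\zeta_s|\le2\eta|\zeta|/(1+s^2)$. Since $u-J\xi=\frac2\pi\int_0^\infty u_s\,ds$, we obtain
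\[ \|u\|_W\le3|\Lambda\xi|+2\eta|\zeta|\le4|\zeta|/C . \]
On the other hand, $\|\sqrt{I+L}\,u\|=\|J\zeta\|\ge|\zeta|/2$.
\end{proof}

\begin{lemma}\label{lem:model}
For every $\eta$, the matrix $\sL$ has an $\eta$-model on $\R^3$ with $W=wI$ and $\log w\in\Lip_c(\R^3)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a finite network.} Write $H=\sum h_\alpha o_\alpha o_\alpha^T$ with a real orthonormal basis $o_\alpha$, and let $s_\alpha=\Lambda o_\alpha$. Then $\sL=\sum(1+zh_\alpha)s_\alpha s_\alpha^T$. Let $R_\alpha$ be the reflection in $s_\alpha^\perp$, acting on functions on the unit sphere of $\R^n$, and set
\[ \mathcal L_z=\tfrac12\sum_\alpha(1+zh_\alpha)|s_\alpha|^2(I-R_\alpha). \]
Partition the sphere into $N$ cells $C_i$ of equal measure and small diameter. Scale the invariant measure so that each cell has measure $4N+1$. Let $\ell_\xi(p)=c\sum\xi_kp_k$, with $c>0$ chosen so that $\|\ell_\xi\|=|\xi|$. Then
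\[ \mathcal L_z\ell_\xi=\ell_{\sL\xi},\qquad\mathcal L_0\ell_\xi=\ell_{\Lambda^2\xi}. \]
Let $F_\xi$ be the step function whose values are the means of $\ell_\xi$ on the cells. For large $N$ we can arrange $\|F_\xi-\ell_\xi\|\le\eta_1|\xi|$ with $\eta_1$ as small as we like, while $\|\mathcal L_z\|$ does not depend on $N$. For step functions $F$ and $\Phi$,
\begin{gather*}
 \langle\mathcal L_zF,\Phi\rangle=\sum_{i\ne j}a_{ij}(F_j-F_i)\overline{(\Phi_j-\Phi_i)},\\
 a_{ij}=\tfrac14\sum_\alpha(1+zh_\alpha)|s_\alpha|^2\,|C_i\cap R_\alpha C_j| .
\end{gather*}
Let $c_{ij}\ge0$ be the value of $a_{ij}$ at $z=0$. Then $|a_{ij}-c_{ij}|\le\varepsilon c_{ij}$.

\emph{Step 2: wiring in $\R^3$.} Let $I_i=[2i-1,2i]$ and
\[
 K_i=(I_i\times[0,2N]\times[0,1])\cup(I_i\times I_i\times[0,3])\cup([0,2N]\times I_i\times[2,3]).
\]
These sets are disjoint and connected, and each has volume $4N+1$. Let $K$ be their union. For $i\ne j$ with $c_{ij}>0$, let $T_{ij}$ be the product of a closed square of area $h$ inside $I_i\times I_j$ with the interval $(1,2)$. This tube joins $K_i$ to $K_j$. Define
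\[
 w_0=k\ \text{ on }K,\qquad w_0=c_{ij}/h\ \text{ on }T_{ij},\qquad w_0=1/k\ \text{ elsewhere}.
\]
Let $\theta=a_{ij}/c_{ij}-1$ on $T_{ij}$, and $\theta=0$ elsewhere.

Let $J\xi$ equal the $i$-th value of $F=F_\xi$ on $K_i$, and interpolate affinely in $x_3$ along the tubes. Extend $J\xi$, linearly in $\xi$, to a Lipschitz function supported in a thin neighbourhood of $K$ and the tubes. We can do this so that $\|J\xi\|_{\R^3\setminus K}\le C_N\sqrt h\,|\xi|$. Let $O$ be a ball containing the supports. Below, $o(1)$ denotes a quantity that tends to zero as $k\to\infty$ with $N$ and $h$ fixed, uniformly in $\xi$ and $\phi$. We have
\[ \int w_0|\nabla J\xi|^2=\langle\mathcal L_0F,F\rangle+o(1)|\xi|^2 . \]
Let $\phi^-_{ij}$ and $\phi^+_{ij}$ be the means of $\phi$ over the bottom and the top of $T_{ij}$. Integrating along the tubes, and using Cauchy--Schwarz where $w_0=1/k$, we get
\[
 \mathfrak a(J\xi,\phi)=\sum_{i\ne j}a_{ij}(F_j-F_i)\overline{(\phi^+_{ij}-\phi^-_{ij})}+o(1)|\xi|\,\|\phi\|_{w_0}.
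\]
Let $\Phi_i$ be the mean of $\phi$ on $K_i$. We have $\|\nabla\phi\|_K\le k^{-1/2}\|\phi\|_{w_0}$. So the trace and Poincar\'e inequalities on the sets $K_i$ let us replace $\phi^-_{ij}$ by $\Phi_i$ and $\phi^+_{ij}$ by $\Phi_j$, with an error of the same form. The sum then becomes
\[
 \langle\mathcal L_zF_\xi,\Phi\rangle=\int_K(J\sL\xi)\,\overline\phi\,dx+\langle\mathcal L_z(F_\xi-\ell_\xi),\Phi\rangle ,
\]
where $\|\Phi\|\le\|\phi\|_K$. Choose first $N$ large, then $h$ small, then $k$ large. Since $|\xi|\le|\Lambda\xi|$, we obtain \eqref{eq:model} for $w_0$, with $\eta/2$ in place of $\eta$.

\emph{Step 3: regularisation.} The bounded Lipschitz functions
\[ \log w_l(x)=\sup_{x'}\big(\log w_0(x')-l|x-x'|\big) \]
decrease to $\log w_0$ almost everywhere. So $\|\phi\|_{w_0}\le\|\phi\|_{w_l}$, and $(w_l-w_0)\nabla J\xi\to0$ in $L^2$. As $w_0$ is bounded below, \eqref{eq:model} holds for $w_l$ when $l$ is large. Finally, multiply $\log w_l$ by a cut-off equal to $1$ on $O$.
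\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
For each $j\ge1$ take $\sL_j$ from Lemma~\ref{lem:mc} with $C=j$, and a $1/(4j)$-model $(w_j,\theta_j,J_j)$ from Lemma~\ref{lem:model}. Let $\Delta_j\subset\R^3$ be a ball containing its set $O$ and the support of $\log w_j$. We translate the models so that these balls lie in disjoint spherical shells around the origin, separated by gaps of width at least $3$. Let $\theta=\theta_j$ on $\Delta_j$, and $\theta=0$ elsewhere. If $d=3$, put $W=(\prod_jw_j)I$. This contains a model of every $\sL_j$, so Lemma~\ref{lem:transfer} applies for every $C=j$.

Now let $d\ge4$, and write points as $(x,y)\in\R^3\times\R^{d-3}$. Choose Lipschitz functions $\tau_j\colon[0,\infty)\to[0,1]$, equal to $1$ near $0$ and supported in $[0,1]$, such that
\[ \varphi_j(x,s)=\tau_j(s)\log w_j(x)\qquad\text{satisfies}\qquad|\nabla\varphi_j(x,s)|\le\frac1{2s}. \]
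This is possible: let $\tau_j$ have very small support, and let it pass from $1$ to $0$ affinely in $\log s$ with very small slope. Define
\begin{gather*}
 w(x,y)=\exp\sum_j\varphi_j(x,|y|),\qquad v(x,y)=(1+|(x,y)|)^{-1},\\
 W=\diag(w,w,w,v,\dots,v).
\end{gather*}
The weight $v$ belongs to $A_2(\R^d)$. To see that $w$ does, let $(x,y)$ and $(x',y')$ lie in a ball of radius $r$. The supports of the $\varphi_j$ are disjoint, so their sum obeys the same gradient bound. Integrate this bound along the polygon through $(x,|y|)$, $(x,|y|+r)$, $(x',|y'|+r)$ and $(x',|y'|)$. The result is
\[ \frac{w(x,y)}{w(x',y')}\lesssim(1+r/|y|)^{1/2}(1+r/|y'|)^{1/2}. \]
Averaging over both points gives $w\in A_2(\R^d)$.

Let $\chi_j(y)$ be a real Lipschitz function of $L^2$ norm one, supported where $\tau_j(|y|)=1$. Extend $\theta$ independently of $y$, and put $J\xi=J_j\xi\otimes\chi_j$. Integrating \eqref{eq:model} in $y$ gives \eqref{eq:model} on $\R^d$, apart from the terms containing $\nabla_y$. These add at most
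\[ 2\|\nabla\chi_j\|\,\|J_j\|\,\sup_{\Delta_j\times\R^{d-3}}v^{1/2} \]
to $\eta$. The functions $\tau_j$ and $\chi_j$ can be chosen before the translation. So this quantity is at most $1/(4j)$ if we place $\Delta_j$ far enough from the origin. Again Lemma~\ref{lem:transfer} applies for every $C=j$.

In both cases $W\le I$ on infinitely many disjoint spherical shells of width one, so the metric $W^{-1}$ is complete.
\end{proof}

\appendix
\section{Construction of trees}\label{app:trees}

The following saturation argument is standard; compare \cite{LS}.

\begin{lemma}\label{lem:tree}
Consider finitely many small balls with radii in $\delta^{\mathbb Z}$. Suppose that distinct balls of the same radius $r$ have centres at distance at least $4\lambda^2r$. Then they are the balls $\Delta_Q$ of a tree.
\end{lemma}

\begin{proof}
Working from the smallest radius upwards, we attach to each ball $\Delta$ of radius $r$ two open sets $Q\subset\widehat Q$. Call the sets $\widehat Q'$ of the balls of smaller radius \emph{earlier}. Let $Q$ be the union of $\frac12\Delta$ and the earlier sets that meet it. Let $\widehat Q$ be the union of $\lambda^2\Delta$ and the earlier sets that meet it. We show by induction that $\widehat Q\subset2\lambda^2\Delta$, and that any two sets $\widehat Q$ are nested or disjoint.

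Earlier sets have diameter at most $4\lambda^2\delta r=r/2$. Hence $Q\subset\Delta$ and $\widehat Q\subset2\lambda^2\Delta$. In particular, the sets $\widehat Q$ of the same radius are disjoint, and (T1) and (T2) hold.

Suppose that an earlier set meets $Q$. Either it meets $\frac12\Delta$, or it contains or is contained in an earlier set that does. In every case it lies in $Q$. The same reasoning applies to $\widehat Q$, which completes the induction. Since $Q'\cup\lambda^2\Delta_{Q'}\subset\widehat Q'$, we also obtain (T3).
\end{proof}

\end{document}
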